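\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ad}{ad}

\title[A Sturm bound independent of the weight]{A Sturm bound independent of the weight for linear combinations of eigenforms}
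\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any $r$ newforms of level $N$ and equal weight are linearly independent on their first $C(N)r$ Fourier coefficients. The bound does not depend on the weight, and its order in $r$ is optimal. As a consequence, $\Delta^n$ and the generating series for sums of $2n$ squares have non-zero components along a positive proportion of the eigenforms of their weight.
\end{abstract}

\maketitle

\section{Introduction}

A classical problem about modular forms asks how many Fourier coefficients are needed to recognize them. For arbitrary forms of weight $k$ on a congruence subgroup $\Gamma$ the answer is about $k[\SL_2(\Z):\Gamma]/12$, and Sturm \cite{Stu} proved that the same number suffices modulo a prime. Far fewer coefficients should suffice for eigenforms. The case of two newforms has been studied by many authors, see for example \cite{GH}, \cite{Mur} and the references in \cite{CG}. Chow and Ghitza \cite{CG} conjecture that, for fixed squarefree level, the number of coefficients needed to separate newforms is eventually constant in the weight.

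This paper treats the problem for any number $r$ of eigenforms of fixed level and weight $k$. Their coefficient sequences are linearly independent, and we ask how early this becomes visible. At least $r$ coefficients are needed, and Sturm's bound gives $O(k)$. Some bounds independent of $k$ can be extracted from known results. For a fixed character, the finite generation of the $p$-adic Hecke algebra yields a bound exponential in $r$. In level one, the work of Nicolas and Serre \cite{NS} on forms modulo $2$ yields $O(r^2)$. We show that the true order is $r$, in every level and uniformly in the weight.

Read backwards, such a bound is a non-vanishing theorem: a form with a zero of high order at a cusp must involve many eigenforms. The basic example is $\Delta^n$, which lies in a space of cusp forms of dimension $n$. Rouse \cite{Rou} studied the size of its coefficients, and Maeda's conjecture \cite{HM} predicts that all $n$ eigenforms occur in it (see \cite{Bao} for related conditional results). We prove unconditionally that a positive proportion of them occur.

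The proof is $p$-adic. Its main step is a zero estimate (Theorem \ref{t:zero}): in a suitable enlargement $R$ of the $p$-adic Hecke algebra, an operator that kills all forms of weight at most $n$ lies in a power of the radical whose exponent is proportional to $n$. We deduce it from Izumi's theorem, by comparing an upper bound for the dimension of $R$ with a lower bound for the size of certain finite quotients. The upper bound rests on a theorem of Newton and Thorne \cite{NT}. The construction of $R$ and the lower bound use forms that almost commute with the Hecke operators. This device is due to Scholze \cite{Sch}, and Pan \cite{PanNote} used it to prove that the Hecke action on overconvergent forms is locally analytic. The zero estimate shows that a combination of $r$ eigenforms, with the coefficients of index not prime to $Np$ removed, is congruent to a form of weight $O(r)$. Sturm's theorem then finishes the proof. The closest earlier approximation result that we know is Pan's theorem \cite{Pan} on the overconvergence of a single $p$-adic eigenform, which is proved by means of the $p$-adic Langlands correspondence.

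\subsection{Main result}
Let $N,k\geq 1$. An \emph{eigensystem} of level $N$ and weight $k$ is the family $\lambda=(\lambda(m))_{(m,N)=1}$ of eigenvalues of the Hecke operators $T_m$ on a common eigenvector in $M_k(\Gamma_1(N))$. Every $F\in M_k(\Gamma_1(N))$ is uniquely a sum $\sum_\lambda F_\lambda$ of forms in the corresponding eigenspaces, and we put
\[
r(F):=\#\{\lambda:\ F_\lambda\neq0\}.
\]
This is the dimension of the Hecke module generated by $F$. For $\gamma\in\SL_2(\Z)$, we write $\ord(F|_k\gamma)\in\frac1N\Z$ for the least exponent of $q=e^{2\pi iz}$ in the expansion of $F|_k\gamma$.

Our main result is the following (see Theorem \ref{t:congruence} for a version modulo $p$, and \S\ref{ss:proof} for the end of the proof).

\begin{thm}\label{t:main}
For each $N\geq1$ there is a constant $C=C(N)$ such that, for every weight $k\geq1$:
\begin{itemize}
\item[(i)] if $\lambda_1,\dots,\lambda_r$ are distinct eigensystems of level $N$ and weight $k$, then the matrix
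\[
\big(\lambda_i(m)\big),\qquad 1\leq i\leq r,\quad 1\leq m\leq Cr,\quad (m,N)=1,
\]
has rank $r$;
\item[(ii)] every non-zero $F\in M_k(\Gamma_1(N))$ satisfies $\ord(F|_k\gamma)\leq C\,r(F)$ for all $\gamma\in\SL_2(\Z)$.
\end{itemize}
\end{thm}

There are $O_N(k)$ eigensystems of level $N$ and weight $k$. Hence the next statement provides a positive proportion of them.

\begin{cor}\label{c:eta}
If $F\in M_k(\Gamma_1(N))$ has no zeros in the upper half plane, then $r(F)\geq k/(12\,C(N))$. This applies to all eta quotients in $M_k(\Gamma_1(N))$. In particular, there is $c>0$ such that
\[
r(\Delta^n)\geq cn\qquad\text{and}\qquad r\Big(\Big(\sum_{j\in\Z}q^{j^2}\Big)^{2n}\Big)\geq cn\qquad\text{for all }n\geq1.
\]
\end{cor}

The proof does not give an explicit value of $C(N)$, and it does not decide whether $r(\Delta^n)=n$.

\section{Notations}

We fix $N$, a prime $p\geq5$ not dividing $N$, and an embedding $\bar\Q\hookrightarrow\bar\Q_p$. The absolute value of $\bar\Q_p$ is normalized by $|p|=p^{-1}$. We put
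\[
M:=Np,\qquad \Gamma:=\Gamma_0(M^2)\cap\Gamma_1(M).
\]
Unless otherwise stated, constants depend only on $N$ and $p$, and the index of a Hecke operator $T_m$ is prime to $M$.

Let $A_k$ be the $\Q_p$-span of the forms in $M_k(\Gamma)$ with rational $q$-expansion. The graded ring $A:=\bigoplus_{k\geq0}A_k$ is a domain. We write $a_m(F)$ for the coefficient of $q^m$ in $F$, extended linearly to sums of forms of different weights, and
\[
|F|:=\sup_m|a_m(F)|.
\]
The same notation is used for any $q$-series with bounded coefficients. The Hecke and diamond operators preserve integral $q$-expansions \cite[\S12.3--12.4]{DI}, so $|T_mF|\leq|F|$ for $F\in A_k\otimes\bar\Q_p$.

We denote by $G_M$ the Galois group of the maximal extension of $\Q$ unramified outside $M\infty$, and by $\len$ the length of a $\Z_p$-module.

\section{Depleted modular forms}

We introduce the space on which the Hecke algebra will act, and a second norm on it, defined on the supersingular locus.

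\subsection{Depleted forms and Hecke operators}\label{ss:depleted}

The substitution $z\mapsto Mz$ identifies forms on $\Gamma(M)$ with forms on $\Gamma$. Following Katz \cite{Kat}, we may therefore regard elements of $A$ as functions of triples $(E,\alpha,\omega)$ over $\bar\Q_p$. Here $E$ is an elliptic curve, $\alpha:\mu_M\times\Z/M\Z\simeq E[M]$ is a symplectic isomorphism, and $\omega$ is a non-zero invariant differential. A form $g$ of level one is regarded as the element $g(Mz)$ of $A$, that is, as the function $g(E,\omega)$. In all weights,
\begin{equation}\label{e:hecke}
(T_mF)(E,\alpha,\omega)=\frac1m\sum_{\varphi:E\to E'}F(E',\alpha',\omega'),\qquad \varphi^*\omega'=\omega.
\end{equation}
The sum runs over the quotients of $E$ by its subgroups of order $m$, and $\alpha'$ is a level structure determined by $\alpha$ and $\varphi$.

\begin{defi}
A form $F\in A_k$ is \emph{depleted} if $a_m(F)=0$ whenever $(m,M)>1$. We write $\cD_k$ for the space of such forms, and put $\cD:=\bigoplus_{k\geq1}\cD_k$ and $\cD_{\leq n}:=\bigoplus_{1\leq k\leq n}\cD_k$.
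\end{defi}

The $T_m$ act semisimply on $\cD_k$, and $a_1(T_mF)=a_m(F)$. Hence $\cD_k\otimes\bar\Q_p$ has a basis of eigenforms
\[
f_\lambda=\sum_{(m,M)=1}\lambda(m)q^m,
\]
indexed by the systems of eigenvalues $\lambda$ that occur in it. The translations $z\mapsto z+j/M$ normalize $\Gamma$, so removing the coefficients of index not prime to $M$ preserves $M_k(\Gamma)$. Applying this to newforms and Eisenstein series, we see that every eigensystem of level $N$ and weight $k$ occurs in $\cD_k\otimes\bar\Q_p$. Note also that $\cD$ is stable under multiplication by forms of level one, because they are series in $q^M$.

Let $\T$ be the closure of the $\Z_p$-algebra generated by the $T_m$ in $\prod_k\mathrm{End}(\cD_k)$. It is a finite product of complete Noetherian local rings with finite residue fields. It carries a continuous odd two-dimensional pseudo-representation of $G_M$, whose trace and determinant at $\mathrm{Frob}_\ell$ are $T_\ell$ and $T_\ell^2-T_{\ell^2}$ (see \cite[\S2]{Eme} and \cite{Che}). We denote by $\fm$ the Jacobson radical of $\T$.

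Take a prime $\ell\equiv1\pmod M$ with $\ell\not\equiv1\pmod{p^2}$. Then $\ell(T_\ell^2-T_{\ell^2})$ acts on $\cD_k$ by $\ell^k$, and $\ell$ generates $1+p\Z_p$ topologically. Thus for each $u\in1+p\Z_p$ there is an element $[u]\in\T$ that acts on every $\cD_k$ by $u^k$.

\subsection{The supersingular norm}

Let $E_{p-1}$ be the Eisenstein series of level one and weight $p-1$ with constant term $1$. It lifts the Hasse invariant. We put
\[
g_1:=\Delta^{p^2-1},\qquad g_2:=E_{p-1}^2/p.
\]
Let $Y$ be the set of triples $y=(E,\alpha,\omega)$ over $\bar\Q_p$ with $|g_1(y)|=1$ and $|g_2(y)|\leq1$. For $F\in A[g_1^{-1}]$ we define
\[
\|F\|:=\sup_{y\in Y}|F(y)|.
\]
As polynomials in $E_4$ and $E_6$, the forms $\Delta$ and $E_{p-1}$ have no common zero modulo $p$ other than the origin. Hence $\Z_p[E_4,E_6]$ is finite over $\Z_p[\Delta,E_{p-1}]$. It follows that $g_1,g_2$ are algebraically independent and that $A$ is finite over $\Q_p[g_1,g_2]$. It also follows that, for $(E,\alpha,\omega)\in Y$, the curve $E$ has good supersingular reduction and $\omega$ generates its integral differentials.

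\begin{lemma}\label{l:norm}
The function $\|\cdot\|$ is a norm with the following properties.
\begin{itemize}
\item[(i)] If $F=\sum F_k$ with $F_k\in A_k$, then $\|F\|=\max_k\|F_k\|$.
\item[(ii)] For $P\in\Q_p[g_1^{\pm1},g_2]$, the number $\|P\|$ is the Gauss norm of $P$, and $\|PF\|=\|P\|\,\|F\|$.
\item[(iii)] There are $F_1,\dots,F_d\in\cD$ such that, for each $F\in\cD$, one can write
\[
g_1^eF=\sum_jP_jF_j,\qquad e\geq0,\quad P_j\in\Q_p[g_1,g_2],\quad \|P_j\|\,\|F_j\|\leq\|F\|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The set $Y$ is stable under multiplication of $\omega$ by roots of unity. Averaging over the roots of unity of a large order prime to $p$ gives (i).

Let $X^l+b_1X^{l-1}+\dots+b_l$ be the minimal polynomial of $F$ over the normal ring $\Q_p[g_1^{\pm1},g_2]$. Its roots at a given value of $(g_1,g_2)$ are the values of $F$ on the corresponding fibre. Hence $\|F\|=\max_i\|b_i\|^{1/i}$, where $\|b_i\|$ is the Gauss norm. This shows that $\|\cdot\|$ is a norm and proves (ii).

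The same formula shows that the non-zero values of $\|\cdot\|$ lie in $p^{\frac1w\Z}$ for some $w\geq1$. It also shows that the unit ball of $A[g_1^{-1}]$ is the integral closure of $\Z_p[g_1^{\pm1},g_2]$, which is a finite module over this ring. So for $0\leq i<w$ the submodule
\[
\{F\in\cD[g_1^{-1}]:\ \|F\|\leq p^{-i/w}\}
\]
has a finite set of generators, which we may take in $\cD$. The union of these sets satisfies (iii).
\end{proof}

In each weight, the two norms agree up to a factor that is exponential in the weight.

\begin{lemma}\label{l:compare}
There is an integer $c_1\geq1$ such that $p^{-c_1k}\|F\|\leq|F|\leq p^{c_1k}\|F\|$ for all $k$ and all $F\in A_k$.
\end{lemma}

\begin{proof}
Let $F\neq0$. The quotient $f=F^{12}/\Delta^k$ is a rational function of degree $O(k)$ on the connected curve $X=X(M)_{\C_p}$. The number $\|F\|^{12}$ is the supremum of $f$ on the affinoid $|E_{p-1}^{12}/\Delta^{p-1}|\leq p^{-6}$. Thus it equals $\max_i|f(\zeta_i)|$, where $\zeta_1,\dots,\zeta_s$ are the Shilov points of this affinoid. The norm on $q$-expansions is multiplicative and induces the Gauss norm on $\Q_p(j)$. Hence $|F|^{12}=|f(\zeta_0)|$ for a fixed point $\zeta_0$ of the Berkovich curve of $X$ above the Gauss point.

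The points $\zeta_0,\dots,\zeta_s$ are of type $2$, so they are joined by paths of finite length. By the slope formula \cite[Theorem 5.15]{BPR}, the function $\log|f|$ is piecewise affine on these paths, with slopes bounded by $\deg f$. The result follows.
\end{proof}

\subsection{Almost invariant forms}

The forms $g_1$ and $g_2$ play the role of the fake Hasse invariants of \cite{Sch}.

\begin{lemma}\label{l:commute}
Let $t\in\T$ and $F\in\cD$. Then $\|tF\|\leq\|F\|$. Moreover, for $\beta\geq0$ and $P\in\Q_p[g_1^{p^\beta},g_2^{p^\beta}]$,
\[
\|t(PF)-P\cdot tF\|\leq p^{-\beta-1/2}\|P\|\,\|F\|.
\]
\end{lemma}

\begin{proof}
Let $y=(E,\alpha,\omega)\in Y$, and let $y'=(E',\alpha',\omega')$ be a triple occurring in \eqref{e:hecke}. We claim that
\begin{equation}\label{e:invariant}
|g_i(y')-g_i(y)|\leq p^{-1/2},\qquad i=1,2.
\end{equation}
The isogeny $\varphi$ has degree prime to $p$, so it preserves the Hasse invariant. Thus $E_{p-1}(y')\equiv E_{p-1}(y)\pmod p$. Since $|E_{p-1}(y)|\leq p^{-1/2}$, this proves the claim for $g_2$.

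For $g_1$ we use the canonical models of supersingular curves, as in \cite{Ser}. Each supersingular curve over $\bar\F_p$ has a model over $\F_{p^2}$ with Frobenius $-p$, and all isogenies between such models are defined over $\F_{p^2}$. If $\omega$ is rational on such a model, then so is $\omega'$, and $\Delta^{p^2-1}$ takes the value $1$ at both. By homogeneity, the two values remain equal after any base change and any rescaling of $\omega$ by a unit. Now the Hasse invariant of $E$ vanishes modulo $p^{1/2}$, and the supersingular locus is reduced by Igusa's theorem. So $E$ modulo $p^{1/2}$ is the base change of a supersingular curve over $\bar\F_p$. The \'etale isogeny $\varphi$ modulo $p^{1/2}$ is then a base change as well. This proves \eqref{e:invariant}.

In particular $y'\in Y$. Raising to the power $p^\beta$, we obtain $|P(y')-P(y)|\leq p^{-\beta-1/2}\|P\|$. By \eqref{e:hecke}, both assertions hold for $t=T_m$. The operators that satisfy both form a closed $\Z_p$-subalgebra, so they hold on $\T$.
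\end{proof}

We write $\|t\|$ for the operator norm of $t$ on $(\cD,\|\cdot\|)$. The next result is a form of \cite[Corollary 3.3]{PanNote}. We include a proof for our norm.

\begin{prop}\label{p:analytic}
There is an integer $a\geq1$ such that $\|t\|\leq p^{-2}$ for all $t\in\fm^a$.
\end{prop}

\begin{proof}
The forms $F_j$ of Lemma \ref{l:norm}(iii) lie in some $\cD_{\leq n}$, on which $\T$ acts through a finite $\Z_p$-algebra. Hence there is $a_0\geq 1$ such that $\|tF_j\|\leq p^{-1/2}\|F_j\|$ for all $j$ and all $t\in\fm^{a_0}$. Given $F\in\cD$, write $g_1^eF=\sum P_jF_j$ as in that lemma. By Lemma \ref{l:commute} with $\beta=0$,
\[
\Big\|g_1^e\cdot tF-\sum_jP_j\cdot tF_j\Big\|\leq p^{-1/2}\|F\|.
\]
So $\|t\|\leq p^{-1/2}$ for $t\in\fm^{a_0}$, and we take $a=4a_0$.
\end{proof}

\section{A zero estimate for Hecke operators}

In this section we enlarge $\T$ to a ring $R$ of dimension at most three, and we study the operators in $R$ that kill all forms of small weight.

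\subsection{The ring $R$}\label{ss:R}

Let $y_1,\dots,y_s$ be generators of $\fm^a$, and put $z_i:=y_i/p$. By Proposition \ref{p:analytic} we have $\|z_i\|\leq p^{-1}$.

\begin{defi}
We denote by $R$ the image of the homomorphism
\[
\T[[Z_1,\dots,Z_s]]\longrightarrow\prod_k\mathrm{End}(\cD_k),\qquad Z_i\longmapsto z_i.
\]
We write $I_n\subset R$ for the annihilator of $\cD_{\leq n}$.
\end{defi}

The ring $R$ is a finite product of complete Noetherian local rings, with radical $\fn=\fm R+(z_1,\dots,z_s)$. It acts diagonally on the eigenforms $f_\lambda$, through characters that we also denote by $\lambda$. Hence it is reduced and has no $p$-torsion. We have $\|t\|\leq1$ for all $t\in R$, and
\begin{equation}\label{e:radical}
\|t\|\leq p^{-1}\qquad\text{for }t\in\fn^a.
\end{equation}

The following lemma says that a non-zero operator is bounded below on a positive proportion of all forms.

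\begin{lemma}\label{l:many}
Let $\tau\in R$ be non-zero. There are $c,\delta>0$, depending on $\tau$, such that for every large $n$ there is a subspace $W_n\subset\cD_{\leq n}$ with
\[
\dim W_n\geq cn^2,\qquad \|\tau F\|=\delta\|F\|\quad\text{for all }F\in W_n.
\]
\end{lemma}

\begin{proof}
Choose a homogeneous $f\in\cD$ with $\tau f\neq0$, and put $\delta:=\|\tau f\|/\|f\|$. Truncating a power series that represents $\tau$, we write $\tau=p^{-j}t+\tau'$ with $t\in\T$ and $\|\tau'\|<\delta$. Choose $\beta$ with $p^{j-\beta}<\delta$. For non-zero $P\in\Q_p[g_1^{p^\beta},g_2^{p^\beta}]$, Lemmas \ref{l:commute} and \ref{l:norm}(ii) give
\[
\|\tau(Pf)-P\cdot\tau f\|<\delta\|P\|\,\|f\|=\|P\cdot\tau f\|.
\]
Hence $\|\tau(Pf)\|=\delta\|Pf\|$. Let $W_n$ be spanned by the forms $g_1^{ip^\beta}g_2^{lp^\beta}f$ of weight at most $n$, where $i,l\geq0$. They are linearly independent, and there are at least $cn^2$ of them.
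\end{proof}

For each minimal prime $\fp$ of $R$, we fix an element $\tau_\fp\notin\fp$ that belongs to all the other minimal primes. Since $R$ is reduced, we have $\tau_\fp\fp=0$.

\subsection{The dimension of $R$}

We need two results on Galois representations. The first one is \cite[Theorem B]{NT}.

\begin{thm}[Newton--Thorne]\label{t:NT}
Let $\rho$ be the $p$-adic Galois representation attached to a cuspidal newform of weight at least $2$ without complex multiplication. Then the Bloch--Kato Selmer group $H^1_f(\Q,\ad\rho)$ vanishes.
\end{thm}

\begin{thm}[Sen, Pan]\label{t:Sen}
Let $\cR$ be a reduced $\Q_p$-affinoid algebra.
\begin{itemize}
\item[(i)] A continuous representation of $\mathrm{Gal}(\bar\Q_p/\Q_p)$ on a finite free $\cR$-module has a Sen polynomial. Its formation commutes with base change, and its roots at a point are the Hodge--Tate--Sen weights at that point.
\item[(ii)] Suppose that $\cR$ carries a continuous odd two-dimensional pseudo-representation of $G_M$. If $0$ is a Hodge--Tate--Sen weight at a Zariski dense set of points, then it is one at every point.
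\end{itemize}
\end{thm}

Part (i) is proved in \cite{Sen}, see also \cite{BC}. For (ii), the Sen polynomials interpolate on the normalization of each component by \cite[Lemma 4.4]{PanNote}, and the constant term vanishes by density (see the proof of \cite[Theorem 4.3]{PanNote}).

\begin{prop}\label{p:dimension}
For every minimal prime $\fp$ of $R$, we have $1\leq\dim R/\fp\leq3$.
\end{prop}

\begin{proof}
Let $\cR\subset R[1/p]$ be the image of $\big(\T\langle Z_1,\dots,Z_s\rangle/(pZ_i-y_i)_i\big)[1/p]$, where the brackets denote the $\fm$-adic completion of the polynomial ring. This is an affinoid algebra, because the $y_i$ generate $\fm^a$. It is reduced, and the characters $\lambda$ are Zariski dense in it. The Galois representation $\rho_\lambda$ attached to each of them has $0$ as a Hodge--Tate weight. By Theorem \ref{t:Sen}(ii), $0$ is a Hodge--Tate--Sen weight at every $\bar\Q_p$-point of $R$.

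By Lemma \ref{l:many}, the rank of $\tau_\fp$ on $\cD_{\leq n}$ is at least $cn^2$. So at least $cn^2$ characters $\lambda$ of weight at most $n$ satisfy $\lambda(\tau_\fp)\neq0$, and these factor through $R/\fp$. Only $O(n)$ of them are Eisenstein, have complex multiplication, or have weight one. Hence we can choose a character $\lambda$ of $R/\fp$, of weight $k\geq2$, to which Theorem \ref{t:NT} applies.

Put $V:=\ad\rho_\lambda$. For each $\ell\mid M$ we have $H^0(\Q_\ell,V(1))=0$, by local-global compatibility and the genericity of the local components of a cusp form (see \cite[\S1]{All}). Thus $H^2(\Q_\ell,V)=0$. The local Euler characteristic formula shows that $H^1(\Q_\ell,V)/H^1_f(\Q_\ell,V)$ has dimension $0$ for $\ell\neq p$, and dimension $4-1=3$ for $\ell=p$. Theorem \ref{t:NT} now gives
\[
\dim H^1(G_M,V)\leq3.
\]

The rigid generic fibre of $\mathrm{Spf}(R/\fp)$ is reduced, of pure dimension $\dim R/\fp-1$. Since $\rho_\lambda$ is odd and absolutely irreducible, the pseudo-representation comes from a representation on an affinoid neighborhood $U$ of $\lambda$. A tangent vector at $\lambda$ gives a first order deformation of $\rho_\lambda$, hence a class in $H^1(G_M,V)$. This linear map is injective. Indeed, the deformation determines the tangent vector on $\T$, hence on the $z_i=y_i/p$, hence on $R$.

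The constant term of the Sen polynomial vanishes at all points of $U$, so it vanishes identically. It therefore vanishes for the deformation attached to any tangent vector. On the other hand, let $\chi$ be the cyclotomic character. For the deformation $\rho_\lambda\otimes(1+\epsilon\log\chi)$, with $\epsilon^2=0$, this constant term is $\pm(k-1)\epsilon\neq0$. So the tangent space is a proper subspace of $H^1(G_M,V)$, and $0\leq\dim R/\fp-1\leq2$.
\end{proof}

\subsection{Ideals of large colength}

Let $D$ be a complete Noetherian local domain of positive dimension, with maximal ideal $\fn_D$. For $0\neq f\in D$, let $\ord_D(f)$ be the largest $j$ such that $f\in\fn_D^j$. We use Izumi's theorem in the form proved by Rees (\cite{Ree}, see also \cite{HS}): there are a $\Z$-valued valuation $v$ of the fraction field of $D$ and an integer $C_0\geq1$ such that
\begin{equation}\label{e:izumi}
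\ord_D(f)\leq v(f)\leq C_0\ord_D(f)\qquad\text{for all }0\neq f\in D.
\end{equation}
The next lemma is a version, for a single ideal, of the principle that a filtration of positive multiplicity is linearly bounded (compare \cite{Mus} and \cite{BLQ}).

\begin{lemma}\label{l:izumi}
Let $D=R/\fp$, with $\fp$ a minimal prime of $R$. There is a constant $C_D$ such that, for every $j\geq1$, every ideal $J\supset\fn_D^j$ and every non-zero $f\in J$,
\[
\len(D/J)\leq C_D\,j^2\ord_D(f).
\]
\end{lemma}

\begin{proof}
For $i\in\Z$ put $\fa_i:=\{x\in D:v(x)\geq i\}$ and $h(i):=\len(D/\fa_i)$. The function $h$ is non-decreasing and vanishes for $i\leq0$. Since $\fa_i\supset\fn_D^i$ for $i\geq 0$, Proposition \ref{p:dimension} gives $h(i)=O(i^3)$.

Let $e:=v(f)$. Multiplication by $f$ embeds $D/\fa_{i-e}$ in $D/\fa_i$. For $i\geq C_0j$ we have $\fa_i\subset\fn_D^j\subset J$ by \eqref{e:izumi}, and therefore
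\[
\len(D/J)\leq\len\big(D/(fD+\fa_i)\big)=h(i)-h(i-e).
\]
Summing over $C_0j<i\leq2C_0j$, we obtain
\[
C_0j\cdot\len(D/J)\leq\sum_{i\leq2C_0j}\big(h(i)-h(i-e)\big)\leq e\,h(2C_0j).
\]
The result follows, since $e\leq C_0\ord_D(f)$.
\end{proof}

\subsection{The zero estimate}

\begin{thm}\label{t:zero}
There is $\theta>0$ such that $I_n\subset\fn^{\lceil\theta n\rceil}$ for all large $n$.
\end{thm}

\begin{proof}
We first show that, for all $F\in\cD_{\leq n}$,
\begin{equation}\label{e:detect}
|a_1(F)|\leq p^{c_1n}\|F\|\qquad\text{and}\qquad\sup_{t\in R}|a_1(tF)|\geq p^{-(c_1+2)n}\|F\|.
\end{equation}
The first inequality follows from Lemmas \ref{l:norm}(i) and \ref{l:compare}. For the second, choose a homogeneous component $F_k$ with $\|F_k\|=\|F\|$, and $m$ prime to $M$ with $|a_m(F_k)|=|F_k|\geq p^{-c_1n}\|F\|$. Put $u:=1+p$ and
\[
t:=T_m\prod_{1\leq j\leq n,\ j\neq k}\big([u]-u^j\big).
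\]
Then $a_1(tF)=a_m(F_k)\prod_{j\neq k}(u^k-u^j)$. The last product has $p$-adic valuation
\[
n-1+v_p\big((k-1)!\,(n-k)!\big)\leq2n,
\]
and \eqref{e:detect} follows.

Now fix a minimal prime $\fp$. Put $\tau:=\tau_\fp$ and $b:=2c_1+4$, and consider the ideal
\[
J_n:=\{t\in R:\ \|t\tau F\|\leq p^{-bn}\|F\|\ \text{ for all }F\in\cD_{\leq n}\}.
\]
It contains $\fp$ and $I_n$, and it contains $\fn^{abn}$ by \eqref{e:radical}. We bound its colength from below.

Let $c$, $\delta$ and $W_n$ be as in Lemma \ref{l:many}, and put $V:=\tau W_n$. Thus $\dim V\geq cn^2$. Let $V^0$ be the unit ball of $V$ for $\|\cdot\|$, and let $\Lambda\subset V^*$ be the dual lattice. Consider the $\Z_p$-linear map
\[
\phi:R\longrightarrow V^*,\qquad\phi(t)(F):=a_1(tF).
\]
By \eqref{e:detect}, its image is a lattice whose dual is contained in $p^{-(c_1+2)n}V^0$. Hence
\[
\phi(R)\supset p^{(c_1+2)n}\Lambda.
\]
On the other hand, each element of $V^0$ is of the form $\tau F$ with $F\in W_n$ and $\|F\|\leq\delta^{-1}$. For $t\in J_n$ we get $|a_1(t\tau F)|\leq\delta^{-1}p^{(c_1-b)n}$. So, as soon as $\delta^{-1}\leq p^n$,
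\[
\phi(J_n)\subset p^{(c_1+3)n}\Lambda.
\]
These two inclusions give $\len(R/J_n)\geq n\dim V\geq cn^3$.

We apply Lemma \ref{l:izumi} to $J=J_n/\fp$ and $j=abn$. Every non-zero element of $J_n/\fp$ has order at least $cn/(C_Da^2b^2)$. There are finitely many minimal primes, so there is $\theta'>0$ such that
\[
I_n\subset\fn^{\lceil\theta'n\rceil}+\fp
\]
for all $\fp$ and all large $n$. Finally, $R$ embeds in the finite $R$-module $R':=\prod_\fp R/\fp$. By the Artin--Rees lemma there is $j_0$ such that $R\cap\fn^jR'\subset\fn^{j-j_0}$ for $j\geq j_0$. The theorem follows with $\theta=\theta'/2$.
\end{proof}

\section{Congruences and Sturm bounds}

In \S\ref{ss:small} and \S\ref{ss:single} we fix a finite extension $L/\Q_p$, a weight $k\geq1$, and a form
\begin{equation}\label{e:F}
F=\sum_{i=1}^r\alpha_if_{\lambda_i}\in\cD_k\otimes L,\qquad|F|=1,
\end{equation}
where $L$ contains the $\alpha_i$ and the values of the $\lambda_i$. No constant will depend on $L$, $k$, $r$ or $F$.

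\subsection{Approximation by forms of small weight}\label{ss:small}

The following elementary estimate, in the spirit of Tur\'an's inequalities for power sums, is the only place where the number of eigenforms enters.

\begin{lemma}\label{l:turan}
There is a constant $c_2>0$ such that $|tF|\leq p^{c_2r-j/a}$ for all $j\geq0$ and all $t\in\fn^j$.
\end{lemma}

\begin{proof}
We give the span of $f_{\lambda_1},\dots,f_{\lambda_r}$ the norm $|\cdot|$. Elements of $\T$ act on it with norm at most $1$. Choose, independently of $F$, generators $x_1,\dots,x_w$ of $\fn$ consisting of generators of $\fm$ and of the $z_i$. Since $px_i\in\T$, each $x_i$ acts with norm at most $p$.

By \eqref{e:radical}, the eigenvalues of $x_i$ have absolute value at most $\rho:=p^{-1/a}$. So $x_i$ is killed on our space by a monic polynomial of degree $r$ whose roots have absolute value at most $\rho$. The remainder of $X^e$ modulo this polynomial has the form $\sum_{d<r}b_dX^d$, with $|b_d|\leq\rho^{e-d}\leq\rho^ep^d$. Hence $x_i^e$ acts with norm at most $\rho^ep^{2r}$.

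A monomial of degree at least $j$ in $x_1,\dots,x_w$ therefore acts with norm at most $\rho^jp^{2wr}$. Every element of $\fn^j$ is a limit of $\T$-linear combinations of such monomials, so we can take $c_2=2w$.
\end{proof}

We put $\eta:=\min(\theta/a,1)$, and fix $n_0$ such that Theorem \ref{t:zero} holds for $n\geq n_0$.

\begin{prop}\label{p:approx}
For each $n\geq n_0$ there are forms $G_j\in\cD_j\otimes L$, for $1\leq j\leq n$, such that
\[
\Big|u^kF-\sum_{j=1}^nu^jG_j\Big|\leq p^{c_2r-\eta n}\qquad\text{for all }u\in1+p\Z_p.
\]
\end{prop}

\begin{proof}
The ring $\T_n:=\T/(\T\cap I_n)$ is finite and free over $\Z_p$. Choose a $\Z_p$-linear section $\sigma$ of the projection $t\mapsto\bar t$ from $\T$ to $\T_n$.

The pairing $(\bar t,G)\mapsto a_1(tG)$ between $\T_n[1/p]$ and $\cD_{\leq n}$ has trivial left kernel. Indeed, if $\bar t$ is in this kernel and $G$ is homogeneous, then $a_m(tG)=a_1(tT_mG)=0$ for all $m$ prime to $M$, so $tG=0$. Hence there is $G=\sum_jG_j\in\cD_{\leq n}\otimes L$ such that
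\[
a_1(tG)=a_1\big(\sigma(\bar t)F\big)\qquad\text{for all }t\in\T.
\]
Since $t-\sigma(\bar t)\in I_n$, Theorem \ref{t:zero} and Lemma \ref{l:turan} give $|a_1(tF)-a_1(tG)|\leq p^{c_2r-\eta n}$. It remains to take $t=[u]T_m$ for all $m$ prime to $M$.
\end{proof}

\subsection{Returning to a single weight}\label{ss:single}

Sturm's theorem does not apply to a sum of forms of different weights. We make the weights equal by replacing the number $u^{-1}$ with a modular form of weight one that is close to $1$.

Fix $e\geq1$ with $p^{-e}\leq\eta/2$, and put $Q:=p^{e+1}$. The series
\[
\frac12-\frac1Q+\sum_{m\geq1}\Big(\#\{d\mid m:d\equiv1\bmod Q\}-\#\{d\mid m:d\equiv-1\bmod Q\}\Big)q^m
\]
belongs to $M_1(\Gamma_1(Q))$. Indeed, it is the average of the Eisenstein series $\frac12L(0,\psi)+\sum_m\sum_{d\mid m}\psi(d)q^m$ over the odd characters $\psi$ modulo $Q$. Dividing by the constant term, we obtain
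\[
\cE\in M_1(\Gamma_1(Q)),\qquad\cE\in1+p^{e+1}q\,\Z_p[[q]].
\]
We put $\Gamma':=\Gamma\cap\Gamma_1(Q)$. This group depends only on $N$ and $p$.

\begin{thm}\label{t:congruence}
There is a constant $C_1$ such that every form $F$ as in \eqref{e:F} has the following properties.
\begin{itemize}
\item[(i)] There is a modular form $H$ on $\Gamma'$, with coefficients in $L$ and of weight at most $C_1r$, such that $|F-H|<1$.
\item[(ii)] There is $m\leq C_1r$ such that $|a_m(F)|=1$.
\end{itemize}
\end{thm}

\begin{proof}
Let $n$ be the least integer with $n\geq n_0$ and $n>2c_2r/\eta$. Thus $n=O(r)$. Let the $G_j$ be as in Proposition \ref{p:approx}, and put $\varepsilon:=p^{c_2r-\eta n}$. Note that $\varepsilon\geq p^{-n}$. Consider
\[
\Phi(x):=\sum_{j=1}^nG_j\,(1+px)^{n-j}-F\sum_{i=0}^n\binom{n-k}{i}p^ix^i.
\]
This is a polynomial of degree at most $n$ in $x$, whose coefficients are bounded $q$-series. For $x\in\Z_p[[q]]$, the last sum differs from $(1+px)^{n-k}$ by a series of norm at most $p^{-n}$. This holds for every $k$, since the binomial coefficients are integers. Applying Proposition \ref{p:approx} with $u=(1+px)^{-1}$, we get
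\[
|\Phi(x)|\leq\varepsilon\qquad\text{for all }x\in\Z_p.
\]
Taking finite differences, we can therefore write $\Phi(x)=\sum_{i=0}^n\Phi_i\binom xi$ with $|\Phi_i|\leq\varepsilon$.

We evaluate at $\xi:=(\cE-1)/p\in p^e\Z_p[[q]]$, using the estimate for binomial polynomials that underlies Amice's theorem \cite{Ami}. The product $\prod_{0\leq l<i}(\xi-l)$ is divisible by $p$ to the power $\sum_{s=1}^e\lceil i/p^s\rceil$, whereas $v_p(i!)=\sum_{s\geq1}\lfloor i/p^s\rfloor$. Hence $\big|\binom\xi i\big|\leq p^{i/p^e}$, and
\[
|\Phi(\xi)|\leq p^{n/p^e}\varepsilon\leq p^{c_2r-\eta n/2}<1.
\]
Now $H:=\sum_{j=1}^nG_j\,\cE^{n-j}$ is a modular form of weight $n$ on $\Gamma'$. We have shown that $|H-\cE^{n-k}F|<1$. Since $\cE\equiv1\pmod p$, this proves (i).

The form $H$ has integral coefficients and non-zero reduction. By Sturm's theorem \cite{Stu}, one of its coefficients of index $m\leq n[\SL_2(\Z):\Gamma']/12$ is a unit. The same then holds for $F$, and (ii) follows after enlarging $C_1$.
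\end{proof}

\subsection{Proof of the main result}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We take for $p$ the least prime $p\geq5$ not dividing $N$, so that all constants depend only on $N$.

(i) The eigensystems $\lambda_i$ remain distinct on the integers prime to $M$, by the Chebotarev density theorem applied to their Galois representations. Hence the forms $f_{\lambda_i}$ of \S\ref{ss:depleted} are linearly independent. Any non-trivial combination of them over $\bar\Q_p$ can be scaled to the form \eqref{e:F}. By Theorem \ref{t:congruence}(ii), it has a non-zero coefficient of index $m\leq C_1r$, and this index is prime to $M$. So the matrix, whose entries are algebraic numbers, has rank $r$.

(ii) Suppose first that $\gamma=1$. By the theory of newforms and of Eisenstein series, we can write
\[
F=\sum_{\lambda:\,F_\lambda\neq0}\ \sum_{d\mid N}\alpha_{\lambda,d}\,h_\lambda(dz),
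\]
where $h_\lambda$ is the newform or primitive Eisenstein series with $a_m(h_\lambda)=\lambda(m)$ for $(m,N)=1$. In weight two we allow $h_\lambda$ to be a multiple of the quasimodular series $E_2$. Let $d_0$ be the least $d$ for which some $\alpha_{\lambda,d}$ is non-zero. If $(m,N)=1$, then a divisor of $N$ that divides $d_0m$ divides $d_0$. Hence
\[
a_{d_0m}(F)=\sum_\lambda\alpha_{\lambda,d_0}\lambda(m).
\]
By (i) this is non-zero for some $m\leq C_1r(F)$. So $\ord(F)\leq NC_1r(F)$.

For general $\gamma$, put $F'(z):=(F|_k\gamma)(Nz)\in M_k(\Gamma_1(N^2))$. We claim that $r(F')=O_N(r(F))$. The number of Eisenstein eigensystems of level $N^2$ and weight $k$ is bounded in terms of $N$, so it suffices to treat a cuspidal component $F_\lambda$. Let $\pi$ be its automorphic representation. Then $F_\lambda|_k\gamma$ corresponds to the restriction to $\mathrm{GL}_2(\mathbb{R})^+$ of a vector of $\pi$ fixed by the principal congruence subgroup of level $N$. We decompose this vector under the group $\mathrm{diag}(\hat\Z^\times,1)$, which acts through Dirichlet characters $\psi$ modulo $N$. Multiplying the $\psi$-component by $\psi^{-1}\circ\det$ does not change its restriction to $\mathrm{GL}_2(\mathbb{R})^+$, and gives a vector of $\pi\otimes\psi^{-1}$ that is also fixed by $\mathrm{diag}(\hat\Z^\times,1)$. After the substitution $z\mapsto Nz$, such a vector is a Hecke eigenvector on $\Gamma_1(N^2)$. Thus $F_\lambda$ contributes at most $N$ eigensystems to $F'$, and the claim follows.

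We conclude by applying the case $\gamma=1$, in level $N^2$, to $F'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:eta}]
Let $\gamma_1,\dots,\gamma_\mu$ represent the cosets $\Gamma_1(N)\backslash\SL_2(\Z)$. The product $\prod_iF|_k\gamma_i$ has level one, weight $k\mu$, and no zeros in the upper half plane. By the valence formula, its order at infinity is $k\mu/12$. Hence $\ord(F|_k\gamma_i)\geq k/12$ for some $i$, and Theorem \ref{t:main}(ii) applies. The two examples in the statement are eta quotients of levels $1$ and $4$, and of weights $12n$ and $n$.
\end{proof}

We end with two consequences of Theorem \ref{t:main}(i).

\begin{ex}
Let $f$ be a newform of level $N$ and any weight, whose coefficient field $K$ has degree $r$. Its Galois conjugates give $r$ distinct eigensystems. Hence the coefficients $a_m(f)$ with $m\leq C(N)r$ span $K$ as a $\Q$-vector space.
\end{ex}

\begin{ex}
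Let $F=a_0+a_\mu q^\mu+\cdots$ be a form of level one, with $\mu\geq1$ and $a_\mu\neq0$. Then $r(F)\geq\mu/C(1)$. So the theta series of an even unimodular lattice of minimum $2\mu$ involves at least $\mu/C(1)$ eigenforms, and the extremal modular form of weight $k$ involves a positive proportion of all the eigenforms of that weight.
\end{ex}

\end{document}
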